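\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\bary}{\mathrm{bar}}

\begin{document}

\title{\bf Coarse Embeddings of Powers of Metric Spaces into Hadamard Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hadamard spaces are the standard metric models of nonpositive curvature. Eskenazis, Mendel and Naor proved that a Banach space which embeds coarsely into one of them has cotype $2+\varepsilon$ for every $\varepsilon>0$. Their invariant does not detect $2$-uniformly convex spaces, which leaves open whether all such spaces embed. In this paper, we answer this question in the negative, and we characterize the metric spaces whose $\ell_p$-powers embed.

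The rescaled $\ell_p$-powers of $(M,d)$ embed coarsely, or uniformly, into Hadamard spaces if and only if $(M,d^{p/2})$ has a bi-Lipschitz embedding into a Hadamard space. It already suffices that two fixed scales can be separated by a factor greater than $\sqrt2$. This threshold is optimal, since every metric space attains the factor $\sqrt2$. As consequences, $\ell_2(X)$ embeds if and only if the Banach space $X$ is isomorphic to a Hilbert space, and $\ell_q(\ell_p)$ embeds if and only if $q\le p\le2$.
\end{abstract}

\section{Introduction}

Deciding which metric spaces can be placed inside a nonpositively curved space is a basic problem of large-scale geometry. A weak and useful notion of placement is the coarse embedding, which controls distances only through two arbitrary moduli. Even this weak notion has strong topological consequences when the target is a Hilbert space \citep{Yu}. \citet{Gromov} asked for geometric obstructions to coarse embeddings into infinite-dimensional spaces of nonpositive curvature.

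For Hilbert targets, many obstructions are available. Building on \citet{AMM} and \citet{JR}, \citet{Ran} showed that a Banach space embeds coarsely into a Hilbert space exactly when it is isomorphic to a subspace of some $L_0(\mu)$. However, these arguments rely on positive definite kernels, which general Hadamard spaces do not provide. Ordinary expander graphs do not help either, because a Hadamard space can contain them \citep{Kondo}.

Gromov's question was answered by \citet{EMN}. They proved that Hadamard spaces have sharp metric cotype $2$, an invariant introduced by \citet{MN08}. It follows that a Banach space with a coarse or uniform embedding into a Hadamard space has cotype $2+\varepsilon$ for all $\varepsilon>0$. In particular, $\ell_p$ has no such embedding for $p>2$. To our knowledge, this is the only published restriction on such Banach spaces. The same authors proved that every $2$-uniformly convex Banach space also has sharp metric cotype $2$. Their method therefore leaves open whether these spaces, the closest linear relatives of Hadamard spaces, all embed.

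In this paper, we show that they do not: for $1<p<2$, the space $\ell_2(\ell_p)$ embeds neither coarsely nor uniformly into any Hadamard space. This follows from a general principle. A coarse embedding of the $\ell_p$-powers of a metric space forces a bi-Lipschitz embedding of the space itself, with its metric raised to the power $p/2$. Every bi-Lipschitz obstruction for Hadamard targets thus becomes a coarse one. We also find the exact amount of separation at which the principle starts to apply. This gives the optimal constant in the non-universality theorem of \citet{EMN}.

The closest precedents concern linear targets. \citet{Kalton} proved that a Banach space $X$ embeds linearly into $L_1$ if $\ell_1(X)$ embeds linearly into $L_0$. \citet{AKR} used Kalton's theorem, together with maps that separate two scales, in their study of sketching. \citet{NS} ruled out coarse embeddings of $\ell_2$-powers of hypercubes into Hilbert space by a Fourier-analytic inequality. In place of the linear tools of these works, we use barycentric smoothing in the manner of \citet{MN13} and \citet{EMN}, the cube inequality of \citet{Enflo}, and convex duality.

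The paper proceeds as follows. Section 2 collects the facts about Hadamard spaces and embeddings that we need. Section 3 treats powers of hypercubes, states the general theorem, and shows that its threshold is sharp. Section 4 applies the theorem to Banach spaces, and Section 5 discusses what remains open. The supplementary material completes the proof of the general theorem.

\section{Preliminaries}

\subsection{Hadamard Spaces and Barycenters}

A {\it Hadamard space} is a complete geodesic metric space $(\Hh,d_\Hh)$ such that, whenever $w$ is a midpoint of $x$ and $y$,
\begin{align}
d_\Hh(z,w)^2+\tfrac14 d_\Hh(x,y)^2\le \tfrac12 d_\Hh(z,x)^2+\tfrac12 d_\Hh(z,y)^2\qquad(z\in\Hh). \label{eq:cat}
\end{align}
The class is closed under rescaling the metric, under $\ell_2$-products, and under ultralimits \citep[Part II]{BH}.

We use three standard facts, all of which can be found in \citet{Sturm}. First, any four points satisfy the {\it quadrilateral inequality}
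\begin{align}
d_\Hh(x_1,x_3)^2+d_\Hh(x_2,x_4)^2\le \sum_{i=1}^4 d_\Hh(x_i,x_{i+1})^2,\qquad x_5=x_1. \label{eq:quad}
\end{align}
Second, every finitely supported probability measure $\mu=\sum_i w_i\delta_{x_i}$ has a {\it barycenter} $\bary(\mu)$, which satisfies the {\it variance inequality}
\begin{align}
d_\Hh(\bary(\mu),z)^2+\sum_i w_i\,d_\Hh(\bary(\mu),x_i)^2\le \sum_i w_i\,d_\Hh(x_i,z)^2\qquad(z\in\Hh). \label{eq:var}
\end{align}
Third, barycenters are contracting:
\begin{align}
d_\Hh\Big(\bary\Big(\sum_i w_i\delta_{x_i}\Big),\bary\Big(\sum_i w_i\delta_{y_i}\Big)\Big)\le\sum_i w_i\,d_\Hh(x_i,y_i). \label{eq:contr}
\end{align}

The next lemma is the classical argument of \citet{Enflo}.

\begin{lem}\label{lem:enflo}
Let $V$ be a finite vector space over $\mathbb{F}_2$, let $h:V\to\Hh$, and put $\psi(u)=\E\, d_\Hh(h(x+u),h(x))^2$ with $x$ uniform on $V$. Then $\psi(u+v)\le\psi(u)+\psi(v)$ for all $u,v\in V$.
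\end{lem}

\begin{proof}
Apply \eqref{eq:quad} to the images of $x,\ x+u,\ x+u+v,\ x+v$. The endpoints of each diagonal differ by $u+v$. Averaging over $x$ gives $2\psi(u+v)\le2\psi(u)+2\psi(v)$.
\end{proof}

Embedding problems with prescribed bounds reduce to finite sets.

\begin{lem}\label{lem:finite}
Let $Y$ be a set and let $l,u:Y\times Y\to[0,\infty)$. Suppose that every finite $F\subseteq Y$ has a map $\phi_F$ into a Hadamard space $\Hh_F$ with $l(x,y)\le d_{\Hh_F}(\phi_F(x),\phi_F(y))\le u(x,y)$ on $F\times F$. Then $Y$ has a map into a Hadamard space with the same bounds.
\end{lem}

\begin{proof}
Fix $y_0\in Y$ and consider the finite subsets that contain $y_0$. Choose an ultrafilter on this collection which contains $\{F: F\supseteq F_0\}$ for every finite $F_0$. The ultraproduct of the pointed spaces $(\Hh_F,\phi_F(y_0))$ is geodesic and satisfies \eqref{eq:cat}, so its completion is a Hadamard space. Since $u$ is finite, $y\mapsto(\phi_F(y))_F$ is a well-defined map into it, and the bounds pass to the limit.
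\end{proof}

\subsection{Embeddings, Gaps and Powers}

Consider a family of metric spaces $(Y,d_Y)$, each with a map $f_Y$ into some Hadamard space. Suppose that there are nondecreasing functions $\omega,\Omega$, common to the family, such that
\begin{align*}
\omega(d_Y(x,y))\le d_\Hh(f_Y(x),f_Y(y))\le\Omega(d_Y(x,y)).
\end{align*}
The family {\it embeds coarsely} if this is possible with $\Omega$ finite and $\omega(t)\to\infty$ as $t\to\infty$. It {\it embeds uniformly} if this is possible with $\omega(t)>0$ for $t>0$ and $\Omega(t)\to0$ as $t\to0$. For a single space, these are the usual notions.

Let $0<r<R$. We say that $f:Y\to\Hh$ has {\it gap $K$ at scales $(r,R)$} if
\begin{align*}
d_Y(x,y)\le r&\ \Longrightarrow\ d_\Hh(f(x),f(y))\le1,\\
d_Y(x,y)\ge R&\ \Longrightarrow\ d_\Hh(f(x),f(y))\ge K.
\end{align*}
Both kinds of embedding produce every gap $K$, at scales common to the family, once the target metric is multiplied by a constant $c>0$. In the coarse case, take $r=1$, choose $c$ with $c\,\Omega(1)\le1$, and choose $R>1$ with $c\,\omega(R)\ge K$. In the uniform case, take $R=1$ and $c=K/\omega(1)$, and choose $r<1$ with $c\,\Omega(r)\le1$.

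Let $(M,d)$ be a metric space and let $1\le p<\infty$. The {\it $\ell_p$-powers} of $M$ are the sets $M^n$ with the metrics
\begin{align*}
d_{n,s}(x,y)=s\Big(\sum_{i=1}^n d(x_i,y_i)^p\Big)^{1/p}\qquad(n\in\mathbb{N},\ s>0).
\end{align*}
All Banach spaces below are real. For a Banach space $X$, we write $\ell_p(X)$ for the space of $p$-summable sequences in $X$. It contains an isometric copy of every $\ell_p$-power of $X$.

\section{Coarse Embeddability of Powers}

\subsection{Hypercube Case}

We begin with a case in which the obstruction is a single explicit inequality. Let $e_{jk}$ $(1\le j,k\le n)$ be the standard basis of the matrix space $\mathbb{F}_2^{n\times n}$, and let $w_j=\sum_k e_{jk}$. Let $x$ be uniform on $\mathbb{F}_2^{n\times n}$. Independently of $x$ and of each other, let $\eta_j$ be uniform on $\{e_{j1},\ldots,e_{jn}\}$ for $j=1,\ldots,n$. Adding $w_j$ flips a whole row, while adding $\eta_1+\cdots+\eta_n$ flips one entry in each row.

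\begin{theorem}\label{thm:cube}
Let $n$ be even. Every map $f$ from $\mathbb{F}_2^{n\times n}$ to a Hadamard space satisfies
\begin{align}
\frac1n\sum_{j=1}^n\E\, d_\Hh(f(x+w_j),f(x))^2\le16\,\E\, d_\Hh(f(x+\eta_1+\cdots+\eta_n),f(x))^2. \label{eq:KS}
\end{align}
\end{theorem}

For Hilbert targets, this is the metric Kwapie\'n--Sch\"utt inequality of \citet{NS}, up to the value of the constant. Our proof starts from iterated barycenters, as does the proof of metric cotype in \citet{EMN}.

\begin{proof}
Write $N$ for the expectation on the right side of \eqref{eq:KS}. Put $g_0=f$ and
\[
g_j(y)=\bary\Big(\frac1n\sum_{k=1}^n\delta_{g_{j-1}(y+e_{jk})}\Big)\qquad(j=1,\ldots,n).
\]
Define
\[
u_j=\E\, d_\Hh(g_j(x+\eta_{j+1}+\cdots+\eta_n),f(x))^2,\qquad
v_j=\E\, d_\Hh(g_{j-1}(x+\eta_j),g_j(x))^2 .
\]
Condition on $x,\eta_{j+1},\ldots,\eta_n$, and apply \eqref{eq:var} with $z=f(x)$ to the barycenter $g_j(x+\eta_{j+1}+\cdots+\eta_n)$. The argument of $g_j$ here is uniformly distributed, so averaging gives $u_j+v_j\le u_{j-1}$. Since $u_0=N$,
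\begin{align}
u_j\le N\quad(0\le j\le n),\qquad \sum_{j=1}^n v_j\le N. \label{eq:uv}
\end{align}

Let $\psi_j(w)=\E\, d_\Hh(g_{j-1}(x+w),g_{j-1}(x))^2$. The triangle inequality through $g_j(x)$ gives
\[
\frac1{n^2}\sum_{k,l}\psi_j(e_{jk}+e_{jl})\le4v_j .
\]
The average over $k\ne l$ is therefore at most $4v_jn/(n-1)\le8v_j$. Split the $j$-th row into $n/2$ pairs uniformly at random. Lemma \ref{lem:enflo} then gives $\psi_j(w_j)\le(n/2)\cdot8v_j$, and by \eqref{eq:uv},
\[
\frac1n\sum_{j=1}^n\psi_j(w_j)\le4N .
\]

Finally, let $j$ be uniform on $\{1,\ldots,n\}$ and put $y=\eta_j+\cdots+\eta_n$. Consider the path
\[
f(x),\quad g_{j-1}(x+y),\quad g_{j-1}(x+w_j+y),\quad f(x+w_j).
\]
Its three steps have mean squared lengths at most $N$, $4N$ and $N$. By Minkowski's inequality, the left side of \eqref{eq:KS} is at most $(1+2+1)^2N$.
\end{proof}

\begin{example}[mixed norms]\label{ex:mixed}
Let $1\le p<q<\infty$. Regard $\mathbb{F}_2^{n\times n}$ as the set of zero--one matrices in $\ell_q(\ell_p)$, with the $\ell_p$-norm along rows, and multiply it by $rn^{-1/q}$. The pairs on the right side of \eqref{eq:KS} are then at distance $r$. The pairs on the left are at distance $rn^{1/p-1/q}$, which exceeds any given $R$ for large $n$. So no map from $\ell_q(\ell_p)$ to a Hadamard space has a gap greater than $4$. In particular, $\ell_q(\ell_p)$ embeds neither coarsely nor uniformly.
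\end{example}

\subsection{General Case}

The following is our main result. It covers every metric space, and it lowers the constant $4$ of Example \ref{ex:mixed} to its optimal value.

\begin{theorem}\label{thm:main}
Let $(M,d)$ be a metric space and let $1\le p<\infty$. The following are equivalent.
\begin{enumerate}[(a)]
\item There are $D<\infty$ and a map $\phi$ from $M$ to a Hadamard space such that
\begin{align}
d(x,y)^{p/2}\le d_\Hh(\phi(x),\phi(y))\le D\,d(x,y)^{p/2}\qquad(x,y\in M). \label{eq:snow}
\end{align}
\item The family of $\ell_p$-powers of $M$ embeds coarsely into Hadamard spaces.
\item The family of $\ell_p$-powers of $M$ embeds uniformly into Hadamard spaces.
\item There are $0<r<R$ and $K>\sqrt2$ such that every $\ell_p$-power of $M$ has a map into a Hadamard space with gap $K$ at scales $(r,R)$.
\end{enumerate}
Moreover, if (d) holds, then (a) holds with
\begin{align}
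D=\sqrt5\,\delta^{-3/4}\Big(\frac Rr\Big)^{p/2},\qquad \delta=\min\Big\{1,\frac{K^2-2}{5}\Big\}. \label{eq:D}
\end{align}
\end{theorem}

Three of the implications are immediate. Assume (a), and apply $\phi$ in each coordinate. This maps $(M^n,d_{n,s})$ into the $\ell_2$-product $\Hh^n$, whose metric we multiply by $s^{p/2}$. The image distances lie between $d_{n,s}^{p/2}$ and $D\,d_{n,s}^{p/2}$, so (b) and (c) hold. By Section 2.2, each of (b) and (c) implies (d).

We defer the implication from (d) to (a) to the supplementary material, and describe its idea here. By duality, it is enough to show that $d^p$ satisfies, up to the factor $D^2$, every inequality between squared distances that is valid in all Hadamard spaces. The two sides of such an inequality define two random walks on a high power of $M$. We smooth a given map by taking barycenters along one walk, and apply the inequality to the smoothed map one coordinate at a time. Lemma \ref{lem:enflo} then adds up the contributions of the coordinates. The lengths traveled by the walks are sums of independent terms, so one pair of scales is enough to compare their means.

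\begin{remark}
The dependence on $R/r$ in \eqref{eq:D} is optimal for every $M$. Indeed, the product map above, suitably rescaled, has gap $2$ as soon as $(R/r)^{p/2}\ge2D$. Conversely, \eqref{eq:D} with $K=2$ gives $D\le4.5\,(R/r)^{p/2}$.
\end{remark}

\begin{example}[Heisenberg group]
Let $M$ be the Heisenberg group with a left-invariant Riemannian metric. \citet{Pauls} proved that $M$ has no quasi-isometric embedding into a Hadamard space, so (a) fails for $p=2$. Hence the $\ell_2$-powers of $M$ embed neither coarsely nor uniformly.
\end{example}

\subsection{Sharpness of the Threshold}

The strict inequality $K>\sqrt2$ in Theorem \ref{thm:main} cannot be relaxed, because the gap $\sqrt2$ is always available. The targets that show this are unions of Euclidean orthants, of the kind used by \citet{BHV} to model phylogenetic trees.

\begin{prop}\label{prop:sqrt2}
For every metric space $Y$ and all $0<r<R$, there is a map from $Y$ to a Hadamard space with gap $\sqrt2$ at scales $(r,R)$.
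\end{prop}

\begin{proof}
Let $F\subseteq Y$ be finite. Let $\mathcal{O}$ be the set of $z\in[0,\infty)^F$ whose support has diameter at most $r$ in $Y$, with its intrinsic length metric. It is the Euclidean cone over a finite all-right spherical complex. This complex is flag, since the condition on supports is a condition on pairs. By the theorems of Gromov and Berestovskii \citep[II.5.18 and II.3.14]{BH}, $\mathcal{O}$ is a Hadamard space.

Put $\phi_F(y)=e_y/\sqrt2$, where $e_y$ is the coordinate vector of $y$. Paths through the origin show that all image distances are at most $\sqrt2$. If $d_Y(x,y)\le r$, the two images lie in a common orthant, and their distance is at most $1$. If $d_Y(x,y)>r$, no orthant of $\mathcal{O}$ uses both coordinates. The function $z\mapsto z_x-z_y$ is then $1$-Lipschitz on each orthant, and hence on $\mathcal{O}$. Its values at $\phi_F(x)$ and $\phi_F(y)$ differ by $\sqrt2$, so these two points are at distance exactly $\sqrt2$. Lemma \ref{lem:finite} completes the proof.
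\end{proof}

\begin{example}[exact gap of $\ell_p$]\label{ex:lp}
Let $2<p<\infty$. Condition (a) fails for $M=\mathbb{R}$, since the triangle inequality would give $k^{p/2}\le Dk$ for every $k\in\mathbb{N}$. By Theorem \ref{thm:main} and Proposition \ref{prop:sqrt2}, the largest gap of a map from $\ell_p$ to a Hadamard space is exactly $\sqrt2$, however large $R/r$ may be. This is the sharp quantitative form of the theorem of \citet{EMN} that $\ell_p$ does not embed coarsely.
\end{example}

\section{Application to Banach Spaces}

For Banach spaces, Theorem \ref{thm:main} gives a complete answer in two natural families. Part (ii) below characterizes Hilbert spaces by a condition that involves only large distances and curvature.

\begin{theorem}\label{thm:banach}
Let $X$ be a Banach space and let $1\le p,q<\infty$.
\begin{enumerate}[(i)]
\item The space $\ell_q(X)$ embeds coarsely into a Hadamard space if and only if $(X,\|x-y\|^{q/2})$ has a bi-Lipschitz embedding into a Hadamard space.
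\item The space $\ell_2(X)$ embeds coarsely into a Hadamard space if and only if $X$ is isomorphic to a Hilbert space.
\item The space $\ell_q(\ell_p)$ embeds coarsely into a Hadamard space if and only if $q\le p\le2$.
\end{enumerate}
The same statements hold for uniform embeddings. Whenever one of these spaces fails to embed, its largest gap is exactly $\sqrt2$ at every pair of scales.
\end{theorem}

\begin{proof}
(i) A map on $\ell_q(X)$ with a gap greater than $\sqrt2$ restricts to all $\ell_q$-powers of $X$. Theorem \ref{thm:main} then gives a map $\phi$ satisfying \eqref{eq:snow} with exponent $q/2$. Conversely, given such a $\phi$, the map $(x_i)_i\mapsto(\phi(x_i))_i$ takes values in the $\ell_2$-product of countably many copies of $\Hh$ based at $\phi(0)$. It satisfies the same bounds, so it is both a coarse and a uniform embedding. Together with Proposition \ref{prop:sqrt2}, this also proves the last two assertions of the theorem.

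(ii) If $X$ is isomorphic to a Hilbert space, then (i) applies. Conversely, suppose that $\ell_2(X)$ embeds. By (i), there is $\phi:X\to\Hh$ with $\|x-y\|\le d_\Hh(\phi(x),\phi(y))\le D\|x-y\|$. It is well known that this forces $X$ to be Hilbertian, and we include a short argument. Let $\mathfrak{m}$ be a translation-invariant mean on the abelian group $X$, and put
\[
\chi(v)=\Big(\mathfrak{m}_x\big[d_\Hh(\phi(x+v),\phi(x))^2\big]\Big)^{1/2}.
\]
Then $\chi$ is even, it is subadditive by Minkowski's inequality, and $\|v\|\le\chi(v)\le D\|v\|$. Averaging \eqref{eq:quad} over the parallelograms $x,\ x+u,\ x+u+v,\ x+v$ gives
\[
\chi(u+v)^2+\chi(u-v)^2\le2\chi(u)^2+2\chi(v)^2 .
\]
By subadditivity, the limit $|v|=\lim_{k\to\infty}\chi(kv)/k$ exists, and it inherits all these properties. It is homogeneous over $\mathbb{Q}$ and continuous, so it is an equivalent norm. Replacing $(u,v)$ by $(u+v,u-v)$ reverses the displayed inequality for $|\cdot|$. Thus $|\cdot|$ satisfies the parallelogram law and is a Hilbert norm.

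(iii) Suppose that $\ell_q(\ell_p)$ embeds. Then $q\le p$ by Example \ref{ex:mixed}. Since $\ell_q(\ell_p)$ contains $\ell_p$, Example \ref{ex:lp} gives $p\le2$. Conversely, let $q\le p\le2$. By \citet{Schoenberg}, $(\ell_p,\|x-y\|_p^{q/2})$ embeds isometrically into a Hilbert space, so (i) applies.
\end{proof}

We can now answer the question raised in the introduction.

\begin{example}[$2$-uniformly convex spaces]\label{ex:uc}
Let $1<p<2$ and $E=\ell_2(\ell_p)$. By \citet{BCL}, the norm of $\ell_p$ satisfies
\[
\|u+v\|^2+\|u-v\|^2\ge2\|u\|^2+2(p-1)\|v\|^2 .
\]
Summing over coordinates shows that the norm of $E$ satisfies the same inequality. Thus $E$ is $2$-uniformly convex, and it has sharp metric cotype $2$ by \citet{EMN}. Equivalently, with $w=(x+y)/2$,
\[
\|z-w\|^2+\frac{p-1}{4}\|x-y\|^2\le\frac12\|z-x\|^2+\frac12\|z-y\|^2\qquad(x,y,z\in E).
\]
This is \eqref{eq:cat} with $1/4$ replaced by $(p-1)/4$. Nevertheless, by Theorem \ref{thm:banach}, $E$ embeds neither coarsely nor uniformly into any Hadamard space. Since $p$ may be arbitrarily close to $2$, any decrease of the constant $1/4$ in \eqref{eq:cat} admits spaces that are not even coarsely contained in a Hadamard space.
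\end{example}

\section{Conclusion}

We proved that, for the powers of a metric space, coarse and uniform embeddability into Hadamard spaces are both equivalent to a bi-Lipschitz condition on the space itself. The transition occurs exactly at the gap $\sqrt2$. This determines which of the spaces $\ell_2(X)$ and $\ell_q(\ell_p)$ embed, and it shows that neither sharp metric cotype $2$ nor $2$-uniform convexity is sufficient.

The method needs many independent coordinates. For this reason, it does not classify Banach spaces that fail to contain their own powers. For the same reason, it does not answer the question of \citet{EMN} whether some space of bounded geometry has no coarse embedding into any Hadamard space. A version of Theorem \ref{thm:cube} on graphs of bounded degree would be a natural step toward that question. It would also be useful to have a direct construction of the map in Theorem \ref{thm:main}(a), which we obtain only through duality.

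\newpage
\begin{center}
{\Large\bf Supplementary Material}
\end{center}

\appendix

\section{Proof of Theorem \ref{thm:main}}

It remains to prove that (d) implies (a) with the constant \eqref{eq:D}. We first prepare three lemmas, and then combine them.

\subsection{Lemmas}

Let $F$ be a finite set, and let $a,b$ be symmetric nonnegative matrices indexed by $F$. We call the pair $(a,b)$ {\it valid} if every map $\phi$ from $F$ to a Hadamard space satisfies
\begin{align}
\sum_{x,y\in F}a(x,y)\,d_\Hh(\phi(x),\phi(y))^2\le\sum_{x,y\in F}b(x,y)\,d_\Hh(\phi(x),\phi(y))^2. \label{eq:valid}
\end{align}
Validity is unaffected by changing diagonal entries, or by multiplying both matrices by the same positive constant. We write $\langle a,c\rangle=\sum_{x,y}a(x,y)c(x,y)$.

The first lemma is the duality argument of \citet{LLR}, in the form given for Hadamard spaces by \citet[Proposition 3]{ANN}.

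\begin{lem}\label{lem:dual}
Let $\rho$ be a symmetric nonnegative matrix on $F$ with zero diagonal, and let $D\ge1$. Suppose that $\langle a,\rho\rangle\le D^2\langle b,\rho\rangle$ for every valid pair $(a,b)$. Then there is a map $\phi$ from $F$ to a Hadamard space with
\[
\rho(x,y)\le d_\Hh(\phi(x),\phi(y))^2\le D^2\rho(x,y)\qquad(x,y\in F).
\]
\end{lem}

\begin{proof}
We work in the space of symmetric matrices with zero diagonal. Let $\mathcal{C}$ be the set of matrices $(d_\Hh(\phi(x),\phi(y))^2)_{x,y}$, over all $\Hh$ and $\phi$. It is a convex cone by rescaling and products, and it is closed by ultralimits. Let $\mathcal{K}$ be the compact convex set of matrices $c$ with $\rho\le c\le D^2\rho$ entrywise.

Suppose that $\mathcal{C}$ and $\mathcal{K}$ are disjoint. Then some matrix $w$ satisfies $\langle w,c\rangle\le0$ on $\mathcal{C}$ and $\langle w,c\rangle>0$ on $\mathcal{K}$. Let $a$ and $b$ be the positive and negative parts of $w$. The first property says that $(a,b)$ is valid. The minimum of $\langle w,c\rangle$ over $\mathcal{K}$ is $\langle a,\rho\rangle-D^2\langle b,\rho\rangle$, so the second property contradicts the hypothesis.
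\end{proof}

Let $P$ be a symmetric stochastic matrix on a finite set $V$, and let $(X_k)_{k\ge0}$ be the Markov chain with kernel $P$ and uniform initial law. For $g:V\to\Hh$, put
\[
\mathcal{E}_P(g)=\E\, d_\Hh(g(X_0),g(X_1))^2 .
\]
For $t>0$, let $\theta=t/(1+t)$. Let $T$ be independent of the chain, with $\Pr(T=k)=(1-\theta)\theta^k$ for $k\ge0$. Then $\E T=t$ and $\E T^2=2t^2+t$.

The second lemma is a form of Markov cotype $2$. This notion goes back to \citet{Ball}, and \citet{MN13} established its metric version for Hadamard spaces. We give a proof because the coefficient $2$ below is the source of the threshold $\sqrt2$.

\begin{lem}\label{lem:smooth}
For every $f:V\to\Hh$ there is $g:V\to\Hh$ such that
\begin{align*}
2\,\E\, d_\Hh(f(X_0),g(X_0))^2+t\,\mathcal{E}_P(g)\le\E\, d_\Hh(f(X_0),f(X_T))^2 .
\end{align*}
\end{lem}

\begin{proof}
By \eqref{eq:contr}, the right side of
\[
g(x)=\bary\Big((1-\theta)\delta_{f(x)}+\theta\sum_{y}P(x,y)\delta_{g(y)}\Big)
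\]
is a $\theta$-Lipschitz function of $g\in\Hh^V$ in the maximum metric. Hence this equation has a solution $g$. Put
\[
v(x)=(1-\theta)\,d_\Hh(g(x),f(x))^2+\theta\sum_yP(x,y)\,d_\Hh(g(x),g(y))^2 .
\]
For $z\in\Hh$, put $u_z(x)=d_\Hh(g(x),z)^2$ and $h_z(x)=d_\Hh(f(x),z)^2$. The variance inequality \eqref{eq:var} reads
\[
u_z+v\le(1-\theta)h_z+\theta Pu_z .
\]
The matrix $G=(I-\theta P)^{-1}=\sum_{k\ge0}\theta^kP^k$ has nonnegative entries, so
\[
u_z+Gv\le(1-\theta)Gh_z .
\]
Evaluate this at $x$ with $z=f(x)$, and average over $x\in V$. The right side becomes $\E\, d_\Hh(f(X_0),f(X_T))^2$. The first term on the left becomes $\E\, d_\Hh(f(X_0),g(X_0))^2$. Since $P$ preserves the uniform measure, the second term becomes
\[
\frac{\E\,v(X_0)}{1-\theta}=\E\, d_\Hh(f(X_0),g(X_0))^2+t\,\mathcal{E}_P(g). \qedhere
\]
\end{proof}

The third lemma transfers a valid pair from $F$ to $F^n$. For a symmetric stochastic matrix $A$ on $F$, let $A_n$ be the kernel on $F^n$ that chooses a coordinate uniformly and moves it according to $A$. This kernel is again symmetric.

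\begin{lem}\label{lem:compare}
Let $(A,B)$ be a valid pair of symmetric stochastic matrices on $F$. Let $1\le m\le n$ and $t>0$. Let $(X_k)$ be the chain on $F^n$ with kernel $B_n$ and uniform initial law, and let $T$ be as above. Obtain $Y$ from $X_0$ by choosing $m$ distinct coordinates uniformly and moving each of them independently according to $A$. Then every map $f$ from $F^n$ to a Hadamard space satisfies
\begin{align*}
\E\, d_\Hh(f(X_0),f(Y))^2\le\Big(2+\frac mt\Big)\,\E\, d_\Hh(f(X_0),f(X_T))^2 .
\end{align*}
\end{lem}

\begin{proof}
Let $W=\E\, d_\Hh(f(X_0),f(X_T))^2$, and let $g$ be given by Lemma \ref{lem:smooth} for $P=B_n$. Put
\[
\sigma^2=\E\, d_\Hh(f(X_0),g(X_0))^2,\qquad \tau^2=t\,\mathcal{E}_{B_n}(g),
\]
so that $2\sigma^2+\tau^2\le W$. Fix all coordinates but one, apply \eqref{eq:valid} to $g$ as a function of the remaining coordinate, and average. This gives $\mathcal{E}_{A_n}(g)\le\mathcal{E}_{B_n}(g)$.

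Let $i_1,\ldots,i_m$ be the chosen coordinates, in uniformly random order. For $\varepsilon\in\mathbb{F}_2^m$, let $X^\varepsilon$ agree with $Y$ in the coordinates $i_l$ with $\varepsilon_l=1$, and with $X_0$ in all other coordinates. Given $i_1,\ldots,i_m$, the coordinate pairs of $(X_0,Y)$ are independent. Each pair is exchangeable, because $A$ is symmetric and $X_0$ is uniform. Consequently, for every fixed $\varepsilon$:
\begin{itemize}
\item the pair $(X^\varepsilon,X^{\varepsilon+(1,\ldots,1)})$ has the law of $(X_0,Y)$;
\item for each $l$, the pair $(X^\varepsilon,X^{\varepsilon+e_l})$ has the law of one stationary step of $A_n$.
\end{itemize}
Apply Lemma \ref{lem:enflo} to $\varepsilon\mapsto g(X^\varepsilon)$, writing $(1,\ldots,1)=e_1+\cdots+e_m$, and take expectations. We obtain
\[
\E\, d_\Hh(g(X_0),g(Y))^2\le m\,\mathcal{E}_{A_n}(g)\le\frac mt\,\tau^2 .
\]
Since $Y$ is uniform on $F^n$, the inequalities of Minkowski and Cauchy--Schwarz give
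\[
\big(\E\, d_\Hh(f(X_0),f(Y))^2\big)^{1/2}\le2\sigma+\sqrt{m/t}\;\tau\le\sqrt{2+m/t}\,\sqrt{2\sigma^2+\tau^2}. \qedhere
\]
\end{proof}

\subsection{Proof That (d) Implies (a)}

\begin{proof}
Assume (d), and let $\delta$ and $D$ be as in \eqref{eq:D}. Put $L=5\delta^{-1/2}$. Then
\begin{align}
D^2=\frac L\delta\Big(\frac Rr\Big)^p,\qquad (2+\delta)\Big(1+\frac{18}{L^2}\Big)\le(2+\delta)(1+\delta)\le2+4\delta<K^2. \label{eq:const}
\end{align}
By Lemma \ref{lem:finite}, it suffices to prove \eqref{eq:snow} on each finite set $F\subseteq M$. Put $\rho(x,y)=d(x,y)^p$ on $F$. By Lemma \ref{lem:dual}, it suffices to prove that $\langle a,\rho\rangle\le D^2\langle b,\rho\rangle$ for every valid pair $(a,b)$.

Multiply $a$ and $b$ by a common small constant and adjust their diagonals. This produces a valid pair $(A,B)$ of symmetric stochastic matrices. Put
\[
\alpha=\frac{\langle A,\rho\rangle}{|F|},\qquad\beta=\frac{\langle B,\rho\rangle}{|F|},\qquad\Delta=\max_{x,y\in F}\rho(x,y).
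\]
We must show that $\alpha\le D^2\beta$. If $\beta=0$, then $B$ is diagonal. In that case, \eqref{eq:valid} for an injective map into $\mathbb{R}$ shows that $A$ is diagonal, and so $\alpha=0$. Suppose, for a contradiction, that $\beta>0$ and $\alpha>D^2\beta$.

Let $\xi_1,\xi_2,\ldots$ be independent copies of $\rho(U,U')$, where $U$ is uniform on $F$ and $U'$ has law $B(U,\cdot)$. Define $\zeta_1,\zeta_2,\ldots$ in the same way from $A$. These variables lie in $[0,\Delta]$ and have means $\beta$ and $\alpha$, respectively. Fix $t\ge\Delta/(L\beta)$, let $T$ be the geometric time of mean $t$, independent of the $\xi_k$, and put
\[
m=\lceil\delta t\rceil,\qquad s^p=\frac{r^p}{L\beta t}.
\]
For each $n\ge m$, condition (d) provides a map $f$ from $(F^n,d_{n,s})$ to a Hadamard space with gap $K$ at scales $(r,R)$. We estimate the two sides of Lemma \ref{lem:compare} for this map.

\medskip\noindent{\it Lower bound.} The point $Y$ arises from $X_0$ by moving $m$ distinct coordinates. Therefore $d_{n,s}(X_0,Y)^p$ has the law of $s^p(\zeta_1+\cdots+\zeta_m)$, and
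\begin{align}
\E\, d_\Hh(f(X_0),f(Y))^2\ge K^2\pi_t,\qquad \pi_t=\Pr\big(s^p(\zeta_1+\cdots+\zeta_m)\ge R^p\big). \label{eq:lower}
\end{align}
The number $\pi_t$ does not depend on $n$. As $t\to\infty$, the law of large numbers shows that $s^p(\zeta_1+\cdots+\zeta_m)$ tends in probability to $r^p\delta\alpha/(L\beta)$. By \eqref{eq:const} and the assumption $\alpha>D^2\beta$, this limit exceeds $R^p$. Hence $\pi_t\to1$.

\medskip\noindent{\it Upper bound.} Put $c_k=d_{n,s}(X_{k-1},X_k)^p/r^p$. Our choice of $t$ gives $c_k\le\Delta/(L\beta t)\le1$. So each step of the chain moves the image under $f$ by at most $1$.

Let $\mathcal{G}$ be the event that the coordinates chosen in the first $T$ steps are distinct. Given $T$, its complement has probability at most $T^2/n$. On the complement we use the bound $d_\Hh(f(X_0),f(X_T))\le T$. The complement thus contributes at most $\E T^4/n$ to the mean square.

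On $\mathcal{G}$, we have $d_{n,s}(X_j,X_k)^p=r^p(c_{j+1}+\cdots+c_k)$ for $0\le j\le k\le T$. Let $Z=c_1+\cdots+c_T$. If $Z\le1$, then $d_\Hh(f(X_0),f(X_T))\le1$. If $Z>1$, divide the steps greedily into maximal consecutive blocks, each with sum at most $1$. Two consecutive blocks have total sum greater than $1$, so there are at most $2Z+1\le3Z$ blocks. Each block moves the image by at most $1$. In both cases,
\[
d_\Hh(f(X_0),f(X_T))^2\le1+9Z^2 .
\]
Given $T$ and a sequence of $T$ distinct chosen coordinates, $Z$ has the law of $(\xi_1+\cdots+\xi_T)/(L\beta t)$. Moreover,
\[
\E(\xi_1+\cdots+\xi_T)^2=\E T\cdot\mathrm{Var}(\xi_1)+\E T^2\cdot\beta^2\le t\Delta\beta+(2t^2+t)\beta^2 .
\]
Combining these estimates,
\begin{align}
\E\, d_\Hh(f(X_0),f(X_T))^2\le1+\frac{9}{L^2}\Big(2+\frac{1+\Delta/\beta}{t}\Big)+\frac{\E T^4}{n}. \label{eq:upper}
\end{align}

\medskip\noindent{\it Conclusion.} Insert \eqref{eq:lower} and \eqref{eq:upper} into Lemma \ref{lem:compare}, and let $n\to\infty$ with $t$ fixed. Since $\E T^4<\infty$,
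\[
K^2\pi_t\le\Big(2+\frac{\lceil\delta t\rceil}{t}\Big)\Big(1+\frac{9}{L^2}\Big(2+\frac{1+\Delta/\beta}{t}\Big)\Big).
\]
Letting $t\to\infty$ gives $K^2\le(2+\delta)(1+18/L^2)$, which contradicts \eqref{eq:const}. Hence $\alpha\le D^2\beta$, and the theorem follows.
\end{proof}

\end{document}
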